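\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ls}{\lesssim}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Singular Integral Operators That Characterize Hardy Spaces\footnotetext{{\it 2020 Mathematics Subject Classification.} 42B30, 42B20, 42B35, 30L99.
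\endgraf{\it Key words and phrases.} Hardy space, Calder\'on--Zygmund operator, space of homogeneous type, continuous ellipsoid cover, Fefferman--Stein decomposition.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite systems of Calder\'on--Zygmund operators characterize the Hardy space $H^1$ of a space of homogeneous type with infinite measure and no point masses. No invariance or cancellation is assumed. A system $T$ characterizes $H^1$ if and only if $\mu(E)^{-1}\int_{2B}|T\one_E|\,d\mu$ tends to infinity as the relative measure of a set $E$ in a ball $B$ tends to zero. Such a system also gives an equivalent quasi-norm on $H^p$ for $p$ close to $1$. For operators that preserve mean zero, the only obstruction is a real-valued joint eigenfunction in $L^1/H^1$. These results apply to the variable anisotropic singular integral operators of Bownik, Li, and Li. They also extend the theorem of Janson and Uchiyama to Mikhlin multipliers, and show that the Riesz transforms characterize $H^1$ on every Lipschitz graph.
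\end{abstract}

\section{Introduction}\label{s1}

By the work of Stein and Weiss \cite{sw} and Fefferman and Stein \cite{fs}, an integrable function belongs to $H^1(\R^n)$ exactly when its Riesz transforms are integrable. More generally, a system $T=(T_1,\dots,T_m)$ of singular integral operators is said to \emph{characterize} $H^1$ if
\begin{equation}\label{char}
H^1=\{f\in L^1:\ T_1f,\dots,T_mf\in L^1\}.
\end{equation}
The dual form of \eqref{char} is the Fefferman--Stein decomposition $\BMO=L^\infty+\sum_jT_j^*L^\infty$. It is a classical problem to decide which systems have this property. For Fourier multipliers with a smooth symbol $a=(a_1,\dots,a_m)$, homogeneous of degree zero, the answer is that $a(\xi)\ne a(-\xi)$ for all $\xi\ne0$. Necessity is due to Janson \cite{j} and sufficiency to Uchiyama \cite{u}. Janson also treated transforms of regular martingales by fixed matrices, where the condition is the absence of a common real eigenvector. Uchiyama's construction was carried over to homogeneous groups by Christ and Geller \cite{cg} and, recently, to the Dunkl setting by Dziuba\'nski and Hejna \cite{dh}. These results depend on an invariance of the operators and on a calculus in which they can be inverted.

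Neither is available for the Hardy spaces $H^p(\Theta)$ with pointwise variable anisotropy of Dekel, Petrushev, and Weissblat \cite{dpw}. These spaces are built on the ellipsoid covers $\Theta$ of Dahmen, Dekel, and Petrushev \cite{ddp}, and they include the anisotropic Hardy spaces of Bownik \cite{b}. Bownik, Li, and Li \cite{bll} introduced the corresponding singular integral operators and proved that they map $H^p(\Theta)$ to $L^p$ and, under moment conditions, to $H^p(\Theta)$. This paper is about the converse question: when do such operators determine the Hardy space? The question makes sense on any space of homogeneous type in the sense of Coifman and Weiss \cite{cw71,cw77}. To our knowledge, no criterion for general Calder\'on--Zygmund operators has been given even on the real line.

Let $X$ be a space of homogeneous type whose measure $\mu$ is infinite and has no point masses, normalized as in Section \ref{s2}. Let $T$ be any finite system of Calder\'on--Zygmund operators on $X$. Our main result, Theorem \ref{t1}, states that \eqref{char} holds if and only if
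\begin{equation}\label{test}
\frac1{\mu(E)}\int_{2B}|T\one_E|\,d\mu\longrightarrow\infty
\qquad\text{as }\ \frac{\mu(E)}{\mu(B)}\to0,
\end{equation}
uniformly over balls $B$ and measurable sets $E\subset B$. In that case the left side of \eqref{test} grows like $\log(\mu(B)/\mu(E))$. For the Hilbert and Riesz transforms this growth is classical \cite{sw59,s69}. The point of the theorem is that this property of indicator functions implies the whole characterization. It also implies the analogous equivalence of quasi-norms on $H^p$ for $p$ close to $1$ (Theorem \ref{t3}).

For operators that preserve mean zero there is a second criterion, which has the form of Janson's martingale theorem. By Theorem \ref{t2}, \eqref{char} fails if and only if there are a real-valued $h\in L^1\setminus H^1$ and numbers $\lambda_j$ such that
\begin{equation}\label{eig}
T_jh-\lambda_jh\in H^1\qquad\text{for }j=1,\dots,m.
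\end{equation}
This condition can often be checked by algebra. We use it to settle the problem for all systems of Mikhlin multipliers, which gives a new proof of Uchiyama's theorem for systems containing the identity. We also use it to prove \eqref{char} for the Riesz transforms on an arbitrary Lipschitz graph in $\R^{n+1}$.

The results have two limitations. We obtain no criterion for small $p$, whereas the boundedness theorems of \cite{bll} cover all $0<p\le1$. We also require regularity of the kernel in both variables, whereas \cite{bll} requires it in one.

The proof uses neither subharmonicity nor Uchiyama's construction. We take Calder\'on--Zygmund decompositions of $f$ at heights $2^N$ apart and form the usual atoms, as in \cite{ms2}. The operator $T$ almost commutes with this decomposition. Estimates of that kind go back to Bourgain \cite{bo}, see also Kislyakov and Kruglyak \cite{kk}. Since only one height in $N$ is used, the total error is $O(N^{-1}\|f\|_{H^1})$. Next, cancellation inside an atom increases a sum of local averages which never exceeds $\|f\|_1$. So if $\|f\|_1$ is much smaller than $\|f\|_{H^1}$, most atoms have almost constant argument on a small set, and can be replaced by multiples of indicator functions. The idea of measuring cancellation by the defect in the triangle inequality appears in \cite{j}, and in the work of Ayoush, Stolyarov, and Wojciechowski \cite{asw} and Stolyarov \cite{st} on Sobolev inequalities.

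Section \ref{s2} describes the underlying spaces, and Section \ref{s3} collects the facts about Hardy spaces and singular integrals that we need. Section \ref{s4} contains the decomposition into indicator functions. In Section \ref{s5} we state the main theorems and derive their applications. The theorems are proved in Section \ref{s6}.

We write $U\ls V$ if $U\le CV$, and $U\sim V$ if $U\ls V\ls U$. Unless stated otherwise, constants depend only on the space and on the bounds in the definition of the operators. They never depend on the function, the heights $t,t'$, or the integer $N$. Functions are complex-valued or take values in some $\C^\ell$, and integrals are taken with respect to $\mu$.

\section{Spaces of Homogeneous Type and Ellipsoid Covers}\label{s2}

\begin{definition}\label{d2.1}
A metric space $(X,d)$ with a Borel regular measure $\mu$ is \emph{Ahlfors regular} of dimension $D\ge1$ if
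\[
\mu(B(x,r))\sim r^D\qquad\text{for all }x\in X,\ r>0.
\]
\end{definition}

From now on $X$ is such a space. Balls are open, $x_B$ is the center of $B$, and $cB$ is the concentric ball with $c$ times the radius. Since $\mu$ has no point masses, a measurable set has subsets of every smaller measure.

\begin{remark}\label{r2.2}
Definition \ref{d2.1} is only a normalization. Let $(X,\rho,\mu)$ be a space of homogeneous type with $\mu(X)=\infty$ and no point masses, and put $V(x,y)=\mu(B_\rho(x,\rho(x,y)))$. By Mac\'ias and Segovia \cite{ms1}, $V\sim d^D$ for a metric $d$ that makes $X$ Ahlfors regular. Every $\rho$-ball lies in a $d$-ball of comparable measure and conversely, so $H^1$ and $\BMO$ do not change. If $\rho(y,y')\le\rho(x,y)$, doubling gives $\rho(y,y')/\rho(x,y)\ls(V(y,y')/V(x,y))^c$ for some $c>0$. Hence a Calder\'on--Zygmund kernel for $\rho$ is also one for $d$.
\end{remark}

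\begin{example}\label{e2.3}
A \emph{continuous ellipsoid cover} $\Theta$ of $\R^n$ \cite{ddp} consists of ellipsoids $\theta_{x,t}=x+M_{x,t}(\mathbb B^n)$, where $x\in\R^n$, $t\in\R$, and $\mathbb B^n$ is the unit ball. One requires that $|\theta_{x,t}|\sim2^{-t}$ and that, for some $a_4,a_6>0$,
\begin{equation}\label{shape}
\|M_{x,t}^{-1}M_{y,t+u}\|\ls2^{-a_6u},\qquad \|M_{y,t+u}^{-1}M_{x,t}\|\ls2^{a_4u}
\end{equation}
whenever $u\ge0$ and $\theta_{x,t}$ meets $\theta_{y,t+u}$. The function $\rho_\Theta(x,y)=\inf\{|\theta|:x,y\in\theta\in\Theta\}$ is a quasi-distance. Its ball of radius $r$ lies between two concentric ellipsoids of $\Theta$ of volume comparable to $r$ \cite[Propositions 2.8 and 2.10]{bll}. Thus Remark \ref{r2.2} applies, with $d^D\sim\rho_\Theta$.
\end{example}

Throughout the paper $\tau(u)=\min\{1,\max\{2-u,0\}\}$. We use the Whitney decomposition in the following form.

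\begin{lemma}\label{whit}
Let $\Omega\subsetneq X$ be open. There are balls $B_i=B(x_i,r_i)$ with $r_i=\dist(x_i,X\setminus\Omega)/20$, and functions $\phi_i\ge0$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The balls $\frac15B_i$ are disjoint, and the balls $4B_i\subset\Omega$ have bounded overlap.
\item[\rm(ii)] $\phi_i$ vanishes outside $B_i$ and has Lipschitz constant $\ls1/r_i$. Moreover, $\int\phi_i\sim\mu(B_i)$ and $\sum_i\phi_i=\one_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal family for which the balls $\frac15B_i$ are disjoint. Then the balls $\frac12B_i$ cover $\Omega$. If $x\in4B_i$, then $\dist(x,X\setminus\Omega)\sim r_i$, which gives the bounded overlap. Finally, divide $\tau(2d(\cdot,x_i)/r_i)$ by the sum of these functions over $i$.
\end{proof}

\section{Hardy Spaces and Calder\'on--Zygmund Operators}\label{s3}

Fix $0<\sigma\le1$ and put $\eta=\sigma/2$. An \emph{atom} is a function $a$ that vanishes outside a ball $B$ and satisfies $\int a=0$ and $\|a\|_2\le\mu(B)^{-1/2}$. The space $H^1$ consists of the sums $\sum\lambda_ja_j$ of atoms with $\sum|\lambda_j|<\infty$, and its dual is $\BMO$ \cite{cw77}.

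For a ball $B$ of radius $r$, let $\cT(B)$ be the set of functions $\varphi$ that vanish outside $B$ and satisfy $|\varphi|\le1$ and $|\varphi(x)-\varphi(y)|\le(d(x,y)/r)^\eta$. The \emph{grand maximal function} of $f$ is
\[
f^*(x)=\sup\Big\{\frac1{\mu(B)}\Big|\int f\varphi\Big|:\ B\ni x,\ \varphi\in\cT(B)\Big\}.
\]
Let $\cM$ be the uncentered Hardy--Littlewood maximal operator. Then $|f|\ls f^*\le\cM f$ almost everywhere. By \cite{ms2},
\begin{equation}\label{max}
H^1=\{f\in L^1:f^*\in L^1\},\qquad\|f\|_{H^1}\sim\|f^*\|_1.
\end{equation}
For $D/(D+\eta)<p<1$ we put $\|f\|_{H^p}=\|f^*\|_p$. This is equivalent to the atomic quasi-norm of Coifman and Weiss \cite{ms2}.

If $u$ vanishes outside $B=B(x_B,r)$ and $\int u=0$, then
\begin{equation}\label{tail}
u^*(x)\ls\|u\|_1\,r^\eta d(x,x_B)^{-D-\eta}\qquad\text{for }x\notin2B.
\end{equation}
We also need the molecular estimate \cite{cw77}. Let $q>1$ and suppose that
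\begin{equation}\label{mol}
\|R\|_{L^q(2B)}\ls t\mu(B)^{1/q},\qquad|R(x)|\ls t\Big(\frac r{d(x,x_B)}\Big)^{D+\sigma}\quad\text{for }x\notin2B.
\end{equation}
Then $\|R\|_1\ls t\mu(B)$. If in addition $\int R=0$, then $\|R\|_{H^1}\ls t\mu(B)$.

For a measurable subset $E$ of a ball $B$, we write
\[
h_{E,B}=\one_E-\frac{\mu(E)}{\mu(B)}\one_B.
\]

\begin{lemma}\label{log}
{\rm(i)} Let $t>0$ and $N\ge1$. If $u$ vanishes outside $B$, $\int u=0$, and $|u|\ls2^Nt$, then
\[
\|u\|_{H^1}\ls t\mu(B)+N\|u\|_1.
\]
{\rm(ii)} If $E\subset B$ and $\mu(E)>0$, then $\mu(E)\log(\mu(B)/\mu(E))\ls\|h_{E,B}\|_{H^1}+\mu(E)$.
\end{lemma}

\begin{proof}
The weak type inequality for $\cM$ gives
\[
\int_{2B}u^*\ls t\mu(B)+\int_t^{C2^Nt}\|u\|_1\,\frac{d\lambda}\lambda.
\]
So (i) follows from \eqref{max} and \eqref{tail}.

For (ii), let $g=\log\cM\one_E$. By the theorem of Coifman and Rochberg \cite{cr}, $\|g\|_{\BMO}\ls1$. We have $g=0$ almost everywhere on $E$. By the inequalities of Jensen and Kolmogorov, the mean of $g$ over $B$ is at most $\log(C\mu(E)/\mu(B))$. It remains to pair $g$ with $h_{E,B}$.
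\end{proof}

The space $H^p(\Theta)$ has the quasi-norm $\|M^\circ f\|_p$. Here $M^\circ f(x)$ is the supremum of
\[
|\det M_{x,u}|^{-1}\Big|\int f(y)\varphi(M_{x,u}^{-1}(x-y))\,dy\Big|
\]
over $u\in\R$ and Schwartz functions $\varphi$ whose derivatives up to order $N_p\ge1$ are bounded by $(1+|y|)^{-\widetilde N_p}$. The integers satisfy $a_6\widetilde N_p>a_4N_p+1$, see \cite[Section 3]{bll}.

\begin{lemma}\label{same}
Let $X=\R^n$ be as in Example \ref{e2.3}. If $p\le1$ is close enough to $1$, then $H^p(\Theta)=H^p(X)$ with equivalent quasi-norms.
\end{lemma}

\begin{proof}
Both spaces have atomic decompositions, and the atoms of $H^p(\Theta)$ are bounded multiples of Coifman--Weiss atoms \cite[Theorem 3.10]{bll}. Conversely, let $a$ vanish outside $\theta_{z,t}$ and have mean zero, and let $\rho_\Theta(x,z)=2^{-v}\ge C2^{-t}$. By the mean value theorem and \eqref{shape}, the scale $u$ contributes to $M^\circ a(x)$ at most $C\|a\|_1$ times
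\[
2^u2^{-a_6(t-u)}\quad\text{if }u\le v,\qquad
2^u2^{-a_6(t-v)}2^{(a_4-a_6\widetilde N_p)(u-v)}\quad\text{if }u>v.
\]
Hence $M^\circ a(x)\ls\|a\|_12^v2^{-a_6(t-v)}$. Since $M^\circ$ is bounded on $L^2$, Coifman--Weiss atoms are uniformly bounded in $H^p(\Theta)$ for $p>1/(1+a_6)$.
\end{proof}

\begin{definition}\label{czo}
A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2$ with a kernel $K$ such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ for $f$ of bounded support and almost every $x$ outside that support. The kernel satisfies $|K(x,y)|\ls d(x,y)^{-D}$ and
\[
|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\ls\frac{d(y,y')^\sigma}{d(x,y)^{D+\sigma}}
\qquad\text{if }d(y,y')\le\tfrac12d(x,y).
\]
A finite vector or matrix of such operators is given the same name.
\end{definition}

The identity is allowed, with $K=0$. For $r>0$ let $T^r$ be the operator with kernel
\[
K_r(x,y)=K(x,y)\big(1-\tau(d(x,y)/r)\big),
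\]
and put $T^\#f=\sup_r|T^rf|$. The kernels $K_r$ satisfy the above estimates uniformly, with $r+d(x,y)$ in place of $d(x,y)$. The following facts are standard, see \cite{cw71,cw77} and \cite[Chapter I, \S\S5 and 7]{s}.

\begin{enumerate}
\item[(T1)] $T$ and $T^\#$ are bounded on $L^2$, from $L^1$ to $L^{1,\infty}$, and from $H^1$ to $L^1$. For $f\in L^1$, the symbol $Tf$ always denotes the function given by the weak type extension.
\item[(T2)] Along some sequence $r\to0$, the operators $T^r$ converge weakly on $L^2$ to $T$ minus a multiplication by a bounded function. Consequently, $|Tf|\le T^\#f+C|f|$. Moreover, if $\varphi$ is a Lipschitz function of bounded support, then
\begin{equation}\label{comm}
T(\varphi f)(x)-\varphi(x)Tf(x)=\int K(x,y)\big(\varphi(y)-\varphi(x)\big)f(y)\,d\mu(y)\quad\text{a.e.}
\end{equation}
This identity extends from $L^2$ to $L^1$ by continuity.
\item[(T3)] Let $\beta$ be a bounded matrix-valued function such that $\int\beta\,Ta=0$ for all atoms $a$. Then $\beta T$ is bounded on $H^1$, by the molecular estimate.
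\end{enumerate}

\section{Decomposition into Indicator Functions}\label{s4}

In this section $F\in L^1(X;\C^\ell)$, and $\Lambda$ is a matrix Calder\'on--Zygmund operator with kernel $K$ acting on $\C^\ell$-valued functions. Fix exponents $0<s<1<q\le2$ such that
\begin{equation}\label{exp}
D\Big(\frac1s-\frac1q\Big)<1.
\end{equation}
Define
\[
W=\Big(\cM\big[(F^*+\Lambda^\#F)^s\big]\Big)^{1/s},\qquad\Omega_t=\{W>t\}.
\]
The functions $F^*$ and $\Lambda^\#F$ are lower semicontinuous, so $F^*+\Lambda^\#F\le W$ everywhere. The sets $\Omega_t$ are open. Since $\cM$ is bounded on $L^{1/s,\infty}$ and on $L^{1/s}$, (T1) and \eqref{max} give
\begin{equation}\label{W}
t\mu(\Omega_t)\ls\|F\|_1,\qquad\text{and}\qquad\|W\|_1\ls\|F\|_{H^1}\ \text{ if }F\in H^1.
\end{equation}

\begin{lemma}\label{dens}
If a ball $B$ is not contained in $\Omega_t$ and $A\ge1$, then $\mu(B\cap\Omega_{At})\ls A^{-s}\mu(B)$.
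\end{lemma}

\begin{proof}
We may assume that $A$ is large. Let $G=(F^*+\Lambda^\#F)^s$ and $z\in B\setminus\Omega_t$, and let $B'$ be a ball that meets $B$. If its radius is at least that of $B$, then $z\in3B'$, so the mean of $G$ over $B'$ is at most $Ct^s$. Otherwise $B'\subset3B$. Hence $B\cap\Omega_{At}\subset\{\cM(G\one_{3B})>(At)^s\}$. Since $\int_{3B}G\le t^s\mu(3B)$, the weak type inequality finishes the proof.
\end{proof}

The next lemma shows that $\Lambda$ almost commutes with a cutoff to a Whitney ball. The error is controlled by the height $t$, and not by the integral of $|F|$ over the ball.

\begin{lemma}\label{key}
Let $B=B(x_B,r)$ be a ball such that $21B\not\subset\Omega_t$. Let $\varphi$ and $v$ vanish outside $B$. Assume that $|\varphi|\le1$, that $\varphi$ has Lipschitz constant $\ls1/r$, that $|v|\ls t$, and that $b=\varphi F-v$ has integral zero. Then
\[
R=\Lambda b-\varphi\Lambda F
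\]
satisfies \eqref{mol}.
\end{lemma}

\begin{proof}
Choose $z\in21B\setminus\Omega_t$. Then
\begin{equation}\label{atz}
F^*(z)\le t,\qquad\Lambda^\#F(z)\le t,\qquad\int_{202B}(F^*)^s\ls t^s\mu(B).
\end{equation}
If $x\notin2B$, then $R(x)=\int[K(x,y)-K(x,x_B)]\,b(y)\,d\mu(y)$. The entries of the function $y\mapsto[K(x,y)-K(x,x_B)]\varphi(y)$ belong to $Cr^\sigma d(x,x_B)^{-D-\sigma}\cT(21B)$. Together with $F^*(z)\le t$ and $|v|\ls t$, this gives the second estimate in \eqref{mol}.

Now let $x\in2B$. Since $q\le2$, we have $\|\Lambda v\|_{L^q(2B)}\ls t\mu(B)^{1/q}$. It remains to estimate the commutator \eqref{comm}. Put $\varrho=100r$ and $\tau_k(y)=\tau(2^kd(x,y)/\varrho)$. Since $\varphi(y)=0$ wherever $\tau_0(y)\ne1$, the commutator equals
\begin{equation}\label{split}
-\varphi(x)\Lambda^\varrho F(x)+\sum_{k\ge0}J_k(x),
\end{equation}
where
\[
J_k(x)=\int K(x,y)\big(\varphi(y)-\varphi(x)\big)(\tau_k-\tau_{k+1})(y)F(y)\,d\mu(y).
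\]

To bound the first term, split $y\mapsto K_\varrho(x,y)-K_\varrho(z,y)$ using the function $\tau(d(z,y)/\varrho)$ and the successive differences of the functions $\tau(2^{-l}d(z,y)/\varrho)$, $l\ge0$. The $l$-th piece vanishes outside $B(z,2^{l+1}\varrho)$. By regularity in the first variable, it is bounded by $C2^{-l\sigma}(2^l\varrho)^{-D}$. By regularity in the second variable, its H\"older constant of order $\sigma$ is at most $C(2^l\varrho)^{-D-\sigma}$. Taking the geometric mean of these two bounds shows that its entries lie in $C2^{-l\eta}(2^l\varrho)^{-D}\cT(B(z,2^{l+1}\varrho))$. Summing over $l$, we obtain
\[
|\Lambda^\varrho F(x)|\le|\Lambda^\varrho F(z)|+CF^*(z)\ls t.
\]

For the other terms let $U_k=B(x,2^{1-k}\varrho)$, so that $U_k\subset202B$. The entries of the kernel of $J_k(x)$ lie in $C2^{-k}\mu(U_k)^{-1}\cT(U_k)$. Hence, by \eqref{atz},
\[
|J_k(x)|\ls2^{-k}\inf_{U_k}F^*\ls2^{-k}\min\{F^*(x),\,2^{kD/s}t\}.
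\]
Using \eqref{atz} once more, we get
\[
\|J_k\|_{L^q(2B)}\ls2^{-k}\Big((2^{kD/s}t)^{q-s}\int_{2B}(F^*)^s\Big)^{1/q}\ls2^{-k}2^{kD(1/s-1/q)}\,t\mu(B)^{1/q}.
\]
These bounds are summable by \eqref{exp}.
\end{proof}

We now form Calder\'on--Zygmund decompositions at two heights $t$ and $t'=At$, where $A\ge1$. Write $\Omega=\Omega_t$, and let $B_i$ and $\phi_i$ be given by Lemma \ref{whit}. Put
\[
I_i=\int F\phi_i,\qquad c_i=\frac{I_i}{\int\phi_i},\qquad b_i=(F-c_i)\phi_i,\qquad
g_t=F-\sum_ib_i=F\one_{X\setminus\Omega}+\sum_ic_i\phi_i.
\]
Since $21B_i\not\subset\Omega$, we have $|c_i|\ls t$ and $|g_t|\ls t$. In particular,
\begin{equation}\label{lim}
g_t\to0\ \text{ uniformly as }t\to0,\qquad g_t\to F\ \text{ in }L^1\text{ as }t\to\infty.
\end{equation}
The second limit holds because $\|F-g_t\|_1\le2\int_{\Omega_t}|F|$. The corresponding objects at height $t'$ are written $\Omega'$, $B'_k$, $r'_k$, $\phi'_k$, $I'_k$, $c'_k$, $b'_k$. We write $k\approx i$ if $B'_k$ meets $B_i$.

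\begin{lemma}\label{two}
There are functions $a_i$ and $y_i$, vanishing outside $4B_i$ and bounded by $Ct'$, such that $\int a_i=0$, $\sum_ia_i=g_{t'}-g_t$, and
\begin{gather}
a_i=\sum_kc'_k\phi_i\phi'_k-c_i\phi_i+y_i,\label{ai}\\
\sum_i\|y_i\|_1\le\int_{\Omega\setminus\Omega'}|F|+CA^{-s/D}t'\mu(\Omega'),\label{yi}\\
\sum_i\|a_i\|_1\le\int_{\Omega\setminus\Omega'}|F|+Ce,\qquad
\sum_i\|\Lambda a_i\|_1\le\int_{\Omega\setminus\Omega'}|\Lambda F|+Ce,\label{Lai}
\end{gather}
where $e=t\mu(\Omega)+t'\mu(\Omega')$.

Suppose in addition that $F\in L^2$, and that $\beta$ is a bounded matrix-valued function such that $\beta\Lambda F=0$ and $\int\beta\Lambda a=0$ for all $\C^\ell$-valued atoms $a$. Then
\begin{equation}\label{Hai}
\sum_i\|\beta\Lambda a_i\|_{H^1}\ls\|\beta\|_\infty\,e.
\end{equation}
\end{lemma}

\begin{proof}
Let $k\approx i$. Since $\Omega'\subset\Omega$, we have $20r'_k\le21r_i+r'_k$. Therefore $B'_k\subset4B_i$, and each $k$ is related to boundedly many $i$. Lemma \ref{dens}, applied to $21B_i$, gives
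\begin{equation}\label{small}
\mu(4B_i\cap\Omega')\ls A^{-s}\mu(B_i),\qquad\text{and hence}\qquad r'_k\ls A^{-s/D}r_i.
\end{equation}
Define
\[
c_{ik}=\frac{\int\phi_ib'_k}{\int\phi'_k},\qquad b_{ik}=\phi_ib'_k-c_{ik}\phi'_k,\qquad a_i=b_i-\sum_{k\approx i}b_{ik}.
\]
Then $\int b_{ik}=0$. Since $\sum_i\phi_i=1$ on $B'_k$ and $\int b'_k=0$, we have $\sum_ib_{ik}=b'_k$. All these series converge absolutely in $L^1$. Hence $\int a_i=0$ and $\sum_ia_i=g_{t'}-g_t$.

Formula \eqref{ai} holds with
\[
y_i=\phi_iF\one_{X\setminus\Omega'}+\sum_{k\approx i}c_{ik}\phi'_k.
\]
In the definition of $c_{ik}$ we may subtract from $\phi_i$ its value at the center of $B'_k$. The product of this difference with $\phi'_k$ lies in $C(r'_k/r_i)\cT(21B'_k)$. So by \eqref{small},
\[
|c_{ik}|\ls t'r'_k/r_i\ls A^{-s/D}t'.
\]
This gives the uniform bounds, \eqref{yi}, and the first estimate in \eqref{Lai}.

Apply Lemma \ref{key} to $b_i$ on $B_i$, at height $t$, with $\varphi=\phi_i$. Apply it also to $b_{ik}$ on $B'_k$, at height $t'$, with $\varphi=\phi_i\phi'_k$. Call the remainders $R_i$ and $R_{ik}$. Since $\Lambda$ is continuous from $L^1$ to $L^{1,\infty}$,
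\[
\Lambda a_i=\phi_i\one_{X\setminus\Omega'}\Lambda F+R_i-\sum_{k\approx i}R_{ik}.
\]
We have $\|R_i\|_1\ls t\mu(B_i)$ and $\|R_{ik}\|_1\ls t'\mu(B'_k)$, which proves the second estimate in \eqref{Lai}.

Under the additional assumptions, $b_i$ and $b_{ik}$ are multiples of atoms. Therefore $\beta R_i=\beta\Lambda b_i$ and $\beta R_{ik}=\beta\Lambda b_{ik}$ have integral zero. The molecular estimate now gives \eqref{Hai}.
\end{proof}

The following theorem is the main step of the paper.

\begin{theorem}\label{dec}
Let $F\in H^1\cap L^2$, let $N$ be a positive integer, and put
\[
\cR=N^{-1}\|F\|_{H^1}+N^2\|F\|_1.
\]
There are balls $Q_j$, sets $E_j\subset Q_j$, numbers $\alpha_j>0$, and unit vectors $\nu_j\in\C^\ell$ such that $h_j=\alpha_jh_{E_j,Q_j}$ and $\omega_j=\alpha_j\mu(E_j)$ satisfy the following.
\begin{enumerate}
\item[\rm(i)] $0<\mu(E_j)\le C2^{-sN}\mu(Q_j)$ and $\sum_j\omega_j\le C\cR$.
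\item[\rm(ii)] $\|F-\sum_j\nu_jh_j\|_{H^1}\le C\cR$ and $\sum_j\|h_j\|_{H^1}\le C(N\sum_j\omega_j+\cR)$.
\item[\rm(iii)] $\sum_j\|\Lambda(\nu_jh_j)\|_1\le\|\Lambda F\|_1+C\cR$.
\item[\rm(iv)] If $\beta$ is as in Lemma \ref{two}, then $\sum_j\|\beta\Lambda(\nu_jh_j)\|_{H^1}\le C\|\beta\|_\infty\cR$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: choice of heights.} By \eqref{W}, $\sum_{l\in\Z}2^l\mu(\Omega_{2^l})\ls\|F\|_{H^1}$. Split this sum according to the residue of $l$ modulo $N$. For one of the sets $\mathcal H=\{2^{l_0+Nl}:l\in\Z\}$ we get
\begin{equation}\label{E}
\cE:=\sum_{t\in\mathcal H}t\mu(\Omega_t)\ls N^{-1}\|F\|_{H^1}\le\cR.
\end{equation}
Apply Lemma \ref{two} with $A=2^N$ for every $t\in\mathcal H$. We suppress $t$ from the notation, and a sum over $j$ means a sum over all pairs $j=(t,i)$. We have $\sum_j\|a_j\|_{H^1}\ls2^N\cE<\infty$. By \eqref{lim}, it follows that $F=\sum_ja_j$ in $H^1$. Note that the sets $\Omega\setminus\Omega'$ corresponding to different $t\in\mathcal H$ are disjoint.

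\smallskip
\emph{Step 2: each atom has almost one direction.} Choose a unit vector $\nu_i$ with $I_i=|I_i|\nu_i$. Put
\[
p_{ik}=\int\phi_i\phi'_k,\qquad\omega_i=\sum_kp_{ik}|c'_k|,\qquad
\gamma_i=\sum_kp_{ik}\big(|c'_k|-\operatorname{Re}\langle c'_k,\nu_i\rangle\big)\ge0.
\]
Since $\sum_ip_{ik}=\int\phi'_k$, we have
\begin{equation}\label{om}
\sum_i\omega_i=\sum_k|I'_k|\ls t'\mu(\Omega'),\qquad\text{and therefore}\qquad\sum_j\omega_j\ls\cE.
\end{equation}
Integrating \eqref{ai} gives $I_i=\sum_kp_{ik}c'_k+\int y_i$. Taking the inner product with $\nu_i$, we find that $\gamma_i\le\omega_i-|I_i|+\|y_i\|_1$. Hence
\[
\sum_i\gamma_i\le\sum_k|I'_k|-\sum_i|I_i|+\sum_i\|y_i\|_1.
\]
The first two terms on the right telescope when we sum over $t\in\mathcal H$, and $0\le\sum_i|I_i|\le\|F\|_1$ at every height. Together with \eqref{yi}, this gives
\begin{equation}\label{Y}
Y:=\sum_j\big(\gamma_j+\|y_j\|_1\big)\ls\|F\|_1+2^{-sN/D}\cE.
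\end{equation}

Define
\[
w_i=\sum_k|c'_k|\phi_i\phi'_k,\qquad v_i=y_i+\sum_k(c'_k-|c'_k|\nu_i)\phi_i\phi'_k.
\]
Then $a_i=\nu_iw_i-c_i\phi_i+v_i$ and $\int w_i=\omega_i$. The function $v_i$ vanishes outside $4B_i$, and $|v_i|\ls2^Nt$. For any vector $c$ and any unit vector $\nu$,
\[
\big|c-|c|\nu\big|^2=2|c|\big(|c|-\operatorname{Re}\langle c,\nu\rangle\big).
\]
So the Cauchy--Schwarz inequality gives $\|v_i\|_1\le\|y_i\|_1+(2\omega_i\gamma_i)^{1/2}$. Since $N^22^{-sN/D}\ls1$, we conclude from \eqref{E}--\eqref{Y} that
\begin{equation}\label{v}
N\sum_j\|v_j\|_1\ls NY+N(\cE Y)^{1/2}\ls\cE+N^2Y\ls\cR.
\end{equation}

\smallskip
\emph{Step 3: passage to indicator functions.} We have $p_{ik}|c'_k|\le C_1t'\mu(\frac15B'_k)$ for a fixed constant $C_1$. Put $\alpha_i=C_1t'$, and for $k\approx i$ choose
\[
E_{ik}\subset\tfrac15B'_k\qquad\text{with}\qquad\alpha_i\mu(E_{ik})=p_{ik}|c'_k|.
\]
Let $Q_i=4B_i$, and let $E_i$ be the union of the disjoint sets $E_{ik}$, $k\approx i$. Then $\alpha_i\mu(E_i)=\omega_i$ and $E_i\subset Q_i\cap\Omega'$. Thus the upper bounds in (i) follow from \eqref{small} and \eqref{om}.

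Let $z_i=a_i-\nu_ih_i$ and $\chi_i=\mu(Q_i)^{-1}\one_{Q_i}$. Since $\int a_i=0$, we have $\nu_i\omega_i=I_i-\int v_i$. Therefore
\[
z_i=\nu_i\sum_{k\approx i}\big(|c'_k|\phi_i\phi'_k-\alpha_i\one_{E_{ik}}\big)+\big(I_i\chi_i-c_i\phi_i\big)+\Big(v_i-\chi_i\int v_i\Big).
\]
Each expression in parentheses has integral zero. The $k$-th term of the sum is supported in $B'_k$ and bounded by $Ct'$. The middle term is supported in $Q_i$ and bounded by $Ct$. To the last term we apply Lemma \ref{log}(i). Hence
\[
\|z_i\|_{H^1}\ls t'\sum_{k\approx i}\mu(B'_k)+t\mu(B_i)+N\|v_i\|_1.
\]
By \eqref{E} and \eqref{v},
\begin{equation}\label{z}
\sum_j\|z_j\|_{H^1}\ls\cR.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} The first estimate in (ii) follows from \eqref{z}. Lemma \ref{log}(i) gives $\|h_i\|_{H^1}\ls t\mu(B_i)+N\omega_i$, which proves the second. Next write $\Lambda(\nu_jh_j)=\Lambda a_j-\Lambda z_j$. Then (iii) follows from \eqref{Lai}, \eqref{z}, and (T1), while (iv) follows from \eqref{Hai}, \eqref{z}, and (T3). Finally, we discard the indices with $\mu(E_j)=0$, for which $h_j=0$.
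\end{proof}

\section{Operators That Characterize Hardy Spaces}\label{s5}

Let $T=(T_1,\dots,T_m)$ be a system of Calder\'on--Zygmund operators on $X$.

\begin{definition}\label{kappa}
For $0<\varepsilon<1$ let
\[
\kappa_T(\varepsilon)=\inf\Big\{\frac{\|Th_{E,B}\|_1}{\mu(E)}:\ B\text{ a ball},\ E\subset B,\ 0<\mu(E)\le\varepsilon\mu(B)\Big\}.
\]
\end{definition}

The function $\kappa_T$ is nonincreasing. The kernel estimates and the $L^2$ bound for $T\one_B$ show that $\|Th_{E,B}\|_1$ differs from $\int_{2B}|T\one_E|$ by at most $C\mu(E)$. So \eqref{test} says exactly that $\kappa_T$ is unbounded. We can now state the main results.

\begin{theorem}\label{t1}
The following conditions are equivalent.
\begin{enumerate}
\item[\rm(i)] $H^1=\{f\in L^1:Tf\in L^1\}$.
\item[\rm(ii)] $\|f\|_{H^1}\sim\|f\|_1+\|Tf\|_1$ for all $f\in H^1$.
\item[\rm(iii)] $\BMO=L^\infty+\sum_{j=1}^mT_j^*L^\infty$ modulo constants.
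\item[\rm(iv)] There are $c,C>0$ such that $\kappa_T(\varepsilon)\ge c\log(1/\varepsilon)-C$ for all $\varepsilon$.
\item[\rm(v)] $\kappa_T$ is unbounded.
\end{enumerate}
In fact, there is a number $M_0$, depending only on $X$ and on the bounds in Definition \ref{czo}, such that these conditions hold as soon as $\kappa_T(\varepsilon)\ge M_0$ for one $\varepsilon$.
\end{theorem}

\begin{theorem}\label{t2}
Let $\beta$ be a measurable function on $X$ with values in $m'\times m$ matrices, such that $|\beta(x)v|\sim|v|$ for all $x\in X$ and $v\in\C^m$. Suppose that $S=\beta T$ satisfies $\int Sa=0$ for all atoms $a$. Then the conditions of Theorem \ref{t1} are equivalent to each of the following.
\begin{enumerate}
\item[\rm(vi)] There are no $\lambda\in\C^{m'}$ and real-valued $h\in L^1\setminus H^1$ such that $Sh-h\lambda\in H^1$.
\item[\rm(vii)] For each $\lambda\in\C^{m'}$ there is a constant $C_\lambda$ such that
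\[
\|h\|_{H^1}\le C_\lambda\big(\|h\|_1+\|Sh-h\lambda\|_{H^1}\big)\qquad\text{for all real-valued }h\in H^1.
\]
\end{enumerate}
\end{theorem}

When $\beta$ is the identity, the hypothesis of Theorem \ref{t2} is $T^*1=0$, and (vi) is the criterion \eqref{eig}.

\begin{theorem}\label{t3}
If $T$ satisfies the conditions of Theorem \ref{t1}, then there is $p_0<1$ such that
\[
\|f\|_{H^p}\sim\|f\|_p+\|Tf\|_p\qquad\text{for all }f\in H^p\cap L^2\text{ and }p_0<p\le1.
\]
\end{theorem}

Before proving these theorems we give three applications. The first concerns the variable anisotropic singular integral operators (VASIOs) of \cite[Definition 5.4]{bll}.

\begin{corollary}\label{c1}
Let $\Theta$ be a continuous ellipsoid cover. Suppose that $T_1,\dots,T_m$ and their adjoints are VASIOs of order $1$. The following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] $H^1(\Theta)=\{f\in L^1:Tf\in L^1\}$.
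\item[\rm(b)] $|E|^{-1}\|T(\one_E-|E||\theta|^{-1}\one_\theta)\|_1\to\infty$ as $|E|/|\theta|\to0$, uniformly over $E\subset\theta\in\Theta$.
\item[\rm(c)] There is $p_0<1$ such that $\|f\|_{H^p(\Theta)}\sim\|f\|_p+\|Tf\|_p$ for $f\in H^p(\Theta)\cap L^2$ and $p_0<p\le1$.
\end{enumerate}
If $T_j^*1=0$ for all $j$, they hold exactly when \eqref{eig} has no real-valued solution $h\in L^1\setminus H^1(\Theta)$ for any $\lambda$.
\end{corollary}

\begin{proof}
By \cite[Proposition 5.7]{bll}, $T$ satisfies Definition \ref{czo} on the space of Example \ref{e2.3}. Replacing a ball in Definition \ref{kappa} by a larger ellipsoid of comparable volume, or conversely, changes $h_{E,B}$ by a function of $H^1$ norm $O(|E|)$. Now apply Lemma \ref{same} and Theorems \ref{t1}--\ref{t3}.
\end{proof}

For homogeneous symbols, the next corollary is the theorem of Janson and Uchiyama. The necessity part uses Riesz products, as in \cite{j}.

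\begin{corollary}\label{c2}
Let $a:\R^n\setminus\{0\}\to\C^m$ satisfy $|\partial^\alpha a(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$, and let $T$ be the Fourier multiplier with symbol $a$. Then $T$ characterizes $H^1(\R^n)$ if and only if $|a(\xi)-a(-\xi)|$ is bounded below outside some compact subset of $\R^n\setminus\{0\}$.
\end{corollary}

\begin{proof}
Such multipliers are Calder\'on--Zygmund operators and are bounded on $H^1$. Assume the lower bound, and fix $\lambda\in\C^m$. Put $b=a-\lambda$ and $\Delta(\xi)=|b(\xi)|^2+|b(-\xi)|^2$. Choose $\chi\in C_c^\infty(\R^n\setminus\{0\})$ such that $\Delta$ is bounded below on the support of $1-\chi$. If $h$ is real and $u=Th-h\lambda$, then $\widehat u(\xi)=b(\xi)\widehat h(\xi)$ and $\widehat{\bar u}(\xi)=\overline{b(-\xi)}\,\widehat h(\xi)$. Hence
\[
\widehat h(\xi)=\chi(\xi)\widehat h(\xi)+\frac{1-\chi(\xi)}{\Delta(\xi)}\Big(\overline{b(\xi)}\cdot\widehat u(\xi)+b(-\xi)\cdot\widehat{\bar u}(\xi)\Big).
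\]
The multiplier $\chi$ maps $L^1$ to $H^1$, and the other multipliers are of Mikhlin type. This proves condition (vii) of Theorem \ref{t2}.

Suppose now that the lower bound fails. Then there is $\lambda\in\C^m$ with the following property. For any $L$ and any large $M$, there are $\zeta_1,\dots,\zeta_L\ne0$ with $|\zeta_{l+1}|\ge M|\zeta_l|$ and $|a(\pm\zeta_l)-\lambda|\le1/M$. Let $\phi\ge0$ be a dilate of a fixed Schwartz function, with $\int\phi=1$ and with $\widehat\phi$ supported in $\{|\xi|\le|\zeta_1|/M\}$. Put
\[
h(x)=\phi(x)\Big(\prod_{l=1}^L(1+\cos\zeta_l\cdot x)-1\Big).
\]
Then $h\in H^1$, $\|h\|_1\le2$, and $\widehat h(\zeta_l)=1/2$ for each $l$. Paley's inequality $\sum_l|\widehat h(\zeta_l)|^2\ls\|h\|_{H^1}^2$ gives $\|h\|_{H^1}\gtrsim\sqrt L$.

On the other hand, $h$ is a combination of fewer than $3^L$ functions $\phi(x)e^{i\zeta\cdot x}$, with coefficients at most $1$. Each $\zeta$ lies within $2|\zeta_l|/M$ of some $\pm\zeta_l$. On the spectrum of such a function, rescaled to unit size, $a-\lambda$ and its derivatives are $O(1/M)$. Hence $\|Th\|_1\le2|\lambda|+C3^L/M$. Taking $M\ge3^L$ and letting $L\to\infty$ contradicts Theorem \ref{t1}(ii).
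\end{proof}

In the last application the operators need not satisfy $T^*1=0$. Let $\Gamma\subset\R^{n+1}$, $n\ge2$, be the graph of a Lipschitz function on $\R^n$, with surface measure $\mu$ and unit normal $\mathbf n$. The Riesz transforms on $\Gamma$ are the components of
\[
Rf(x)=\frac2{|\mathbb S^n|}\,\mathrm{p.v.}\int_\Gamma\frac{x-y}{|x-y|^{n+1}}f(y)\,d\mu(y).
\]
They are Calder\'on--Zygmund operators by the theorem of Coifman, McIntosh, and Meyer \cite{cmm}. The subharmonicity argument of \cite{sw} would require solvability of the Dirichlet problem in $L^{n/(n-1)}(\Gamma)$, which fails for general Lipschitz graphs when $n\ge3$. We have not found the following result in the literature in that case.

\begin{corollary}\label{c3}
For every Lipschitz graph $\Gamma$,
\[
H^1(\Gamma)=\{f\in L^1(\Gamma):Rf\in L^1(\Gamma)\},\qquad\BMO(\Gamma)=L^\infty+\sum_{j=1}^{n+1}R_jL^\infty.
\]
\end{corollary}

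\begin{proof}
Embed $\R^{n+1}$ in the real Clifford algebra, so that $uv=-u\cdot v+u\wedge v$ for vectors $u$ and $v$. Put $Sf=\mathbf n\,Rf$. Multiplication by $\mathbf n(x)$ is an isometry, and for real $f$ the values of $Sf$ are sums of scalars and bivectors. We use the following known facts.
\begin{itemize}
\item The Cauchy singular integral $f\mapsto R(\mathbf nf)$ is an involution on Clifford-valued $L^2(\Gamma)$, and Cauchy's theorem gives $\int Sa=0$ for atoms $a$, see \cite{mi}.
\item If $K^*f=\frac12\mathbf n\cdot Rf$ is the adjoint of the double layer potential, then $\frac12I\pm K^*$ are invertible on $H^1(\Gamma)$. This is due to Dahlberg and Kenig \cite{dk}.
\end{itemize}
By the first fact and (T3), $S$ is bounded on Clifford-valued $H^1$ and $S^2=I$. Also, $S$ commutes with right multiplication by constants.

We check condition (vii) of Theorem \ref{t2}. By taking real parts, we may assume that $\lambda=\lambda_0+\lambda_2$, where $\lambda_0$ is a real scalar and $\lambda_2$ is a real bivector. Let $h\in H^1$ be real and put $u=Sh-h\lambda$. Applying $S$ gives
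\[
h(1-\lambda^2)=u\lambda+Su.
\]
So $\|h\|_{H^1}\le C_\lambda\|u\|_{H^1}$ unless $\lambda^2=1$. The scalar part of $\lambda^2$ is $\lambda_0^2-|\lambda_2|^2$, and its bivector part is $2\lambda_0\lambda_2$. Hence $\lambda^2=1$ forces $\lambda=\pm1$. In that case the scalar part of $u$ is $-(2K^*\pm I)h$, and the second fact gives $\|h\|_{H^1}\ls\|u\|_{H^1}$. Since $R_j^*=-R_j$, both assertions follow from Theorems \ref{t1} and \ref{t2}.
\end{proof}

\section{Proofs of Theorems \ref{t1}, \ref{t2}, and \ref{t3}}\label{s6}

\begin{proof}[Proof of Theorem \ref{t1}]
(v)$\Rightarrow$(ii). The bound $\|f\|_1+\|Tf\|_1\ls\|f\|_{H^1}$ is part of (T1). By density, it suffices to prove the reverse bound for $f\in H^1\cap L^2$. Apply Theorem \ref{dec} with $F=f$, $\Lambda=T$, and $\ell=1$. The $\nu_j$ are then complex numbers of modulus one. There is a constant $C_2\ge1$, independent of $f$ and $N$, such that
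\[
\|f\|_{H^1}\le C_2\Big(N\sum_j\omega_j+\cR\Big),\qquad\sum_j\|Th_j\|_1\le\|Tf\|_1+C_2\cR.
\]
Put $M_0=4C_2^2$, and suppose that $\kappa_T(\varepsilon)\ge M_0$. Fix $N\ge4C_2$ so large that Theorem \ref{dec}(i) gives $\mu(E_j)\le\varepsilon\mu(Q_j)$. Then $\|Th_j\|_1\ge M_0\omega_j$ for every $j$. Consequently,
\[
\|f\|_{H^1}\le\frac{C_2N}{M_0}\|Tf\|_1+\Big(\frac N4+C_2\Big)\cR
\le\frac N4\|Tf\|_1+\frac12\|f\|_{H^1}+\frac{N^3}2\|f\|_1.
\]
Since $\|f\|_{H^1}$ is finite, this proves (ii). It also proves the last assertion of the theorem.

(ii)$\Rightarrow$(iv)$\Rightarrow$(v). Apply (ii) to $h_{E,B}$, and use Lemma \ref{log}(ii) together with $\|h_{E,B}\|_1\le2\mu(E)$. This gives (iv), and (v) follows.

(ii)$\Rightarrow$(i). The inclusion of $H^1$ in the right side of (i) is part of (T1). Conversely, let $f\in L^1$ with $Tf\in L^1$. Apply Lemma \ref{two} with $F=f$, $\Lambda=T$, $t=2^{-J}$, and $t'=2^J$. The function $f_J=g_{t'}-g_t=\sum_ia_i$ belongs to $H^1$, because $\sum_i\|a_i\|_{H^1}\ls t'\mu(\Omega_t)<\infty$. By \eqref{Lai} and the first estimate in \eqref{W},
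\[
\|f_J\|_1+\|Tf_J\|_1\ls\|f\|_1+\|Tf\|_1
\]
uniformly in $J$. So by (ii), the norms $\|f_J^*\|_1$ are bounded. By \eqref{lim}, $\int f_J\varphi\to\int f\varphi$ for every test function $\varphi$, and therefore $f^*\le\liminf_Jf_J^*$. Fatou's lemma and \eqref{max} give $f\in H^1$.

(i)$\Rightarrow$(ii). Since $T$ is continuous from $L^1$ to $L^{1,\infty}$, the space $\{f\in L^1:Tf\in L^1\}$ is complete in the norm $\|f\|_1+\|Tf\|_1$. Apply the open mapping theorem.

(ii)$\Leftrightarrow$(iii). The operator $f\mapsto(f,Tf)$ from $H^1$ to $(L^1)^{m+1}$ is bounded below if and only if its adjoint maps $(L^\infty)^{m+1}$ onto $\BMO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Note that $|Sf|\sim|Tf|$ pointwise, and that $S$ is bounded on $H^1$ by (T3).

(i)$\Rightarrow$(vi). If $h\in L^1$ and $Sh-h\lambda\in H^1$, then $Th\in L^1$. So $h\in H^1$ by (i).

(vi)$\Rightarrow$(vii). The real-valued $h\in L^1$ with $Sh-h\lambda\in H^1$ form a real Banach space with the norm $\|h\|_1+\|Sh-h\lambda\|_{H^1}$. By (vi), this space is the real part of $H^1$. Apply the open mapping theorem.

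(vii)$\Rightarrow$(ii). For functions $(f,v)$ with values in $\C\times\C^{m'}$, define $L(f,v)=Sf-v$. We claim that there is a constant $C_*$ such that
\begin{equation}\label{unif}
\|h\|_{H^1}\le C_*\big(\|h\|_1+\|L(\nu h)\|_{H^1}\big)
\end{equation}
for all unit vectors $\nu=(\nu_0,\nu')\in\C\times\C^{m'}$ and all real-valued $h\in H^1$. For a single $\nu$ with $\nu_0\ne0$, this is (vii) with $\lambda=\nu'/\nu_0$. If $\nu_0=0$, it is trivial, since $L(\nu h)=-h\nu'$. Because $L$ is bounded on $H^1$, the inequality for one $\nu$ persists for all nearby unit vectors, with twice the constant. The claim follows from the compactness of the sphere.

Let $f\in H^1\cap L^2$ and put $F=(f,Sf)$, so that $F\in H^1\cap L^2$ and $LF=0$. We have $L=\widetilde\beta\Lambda$, where $\Lambda(f,v)=(Tf,v)$ and $\widetilde\beta(x)(y,v)=\beta(x)y-v$. Moreover, $\int La=0$ for all atoms $a$. Thus all parts of Theorem \ref{dec} apply, with $\widetilde\beta$ in place of $\beta$. Since $\|h_j\|_1\le2\omega_j$, they give, together with \eqref{unif},
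\[
\|F\|_{H^1}\le\sum_j\|h_j\|_{H^1}+C\cR\le C_*\sum_j\big(2\omega_j+\|L(\nu_jh_j)\|_{H^1}\big)+C\cR\le C'\cR.
\]
The constant $C'$ does not depend on $N$. Taking $N\ge2C'$, we obtain
\[
\|f\|_{H^1}\ls\|F\|_{H^1}\ls\|F\|_1\ls\|f\|_1+\|Tf\|_1.
\]
By density, (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $p_1$ with $\max\{s,D/(D+\eta)\}<p_1<1$. All constants below are independent of $p\in[p_1,1]$. Let $f\in H^p\cap L^2$. Then $f^*\in L^p\cap L^2\subset L^1$, so $f\in H^1$.

First apply Lemma \ref{two} with $F=f$, $\Lambda=0$, and $A=2$, at the heights $2^l$, $l\in\Z$. Since $\cM$ is bounded on $L^{p/s}$, this gives a series $f=\sum_ja_j$, convergent in $L^1$, with the following properties. Each $a_j$ has mean zero, vanishes outside a ball $Q_j$, and is bounded by $Ct_j$, and $\sum_jt_j^p\mu(Q_j)\ls\|f\|_{H^p}^p$. The $L^2$ bound and the kernel estimates give $\|T^\#a_j\|_p^p\ls t_j^p\mu(Q_j)$. Hence $\|T^\#f\|_p\ls\|f\|_{H^p}$.

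From now on take $\Lambda=T$. The function $W$ of Section \ref{s4} then satisfies $\|W\|_p\ls\|f\|_{H^p}$. By (T2), the function $u=|f|+|Tf|$ satisfies $u\ls W$ almost everywhere. This proves that $\|u\|_p\ls\|f\|_{H^p}$.

For the converse let $A=2^N$. As in \eqref{E}, choose $\mathcal H=\{2^{l_0+Nl}:l\in\Z\}$ such that
\[
\sum_{t\in\mathcal H}t^p\mu(\Omega_t)\ls N^{-1}\|f\|_{H^p}^p.
\]
For $t\in\mathcal H$, let $a_i$ be the functions of Lemma \ref{two}. By \eqref{tail} and the inequalities of H\"older and Young,
\[
\|a_i^*\|_p^p\ls\mu(B_i)^{1-p}\|a_i\|_{H^1}^p\le t^p\mu(B_i)+t^{p-1}\|a_i\|_{H^1}.
\]
By Theorem \ref{t1}(ii) and \eqref{Lai},
\[
\sum_i\|a_i\|_{H^1}\ls\int_{\Omega\setminus\Omega'}u+t\mu(\Omega)+t'\mu(\Omega').
\]
Since $u\ls t'=At$ outside $\Omega'$, it follows that
\[
\sum_i\|a_i^*\|_p^p\ls A^{1-p}\Big(\int_{\Omega\setminus\Omega'}u^p+t^p\mu(\Omega)+(t')^p\mu(\Omega')\Big).
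\]
Summing over $t\in\mathcal H$, we obtain
\[
\|f\|_{H^p}^p\le C_3\,2^{N(1-p)}\big(\|u\|_p^p+N^{-1}\|f\|_{H^p}^p\big),
\]
where $C_3$ does not depend on $N$ or $p$. Fix $N\ge4C_3$ and put $p_0=\max\{p_1,1-1/N\}$. For $p>p_0$ we have $2^{N(1-p)}\le2$, so the last term can be absorbed into the left side. This completes the proof.
\end{proof}

\end{document}
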